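\documentclass[10pt]{amsart}

\usepackage{amssymb, latexsym, amsfonts, enumitem, amsthm, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SLc}{\mathrm{SL^c}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{{\mathbb{G}_m}}
\newcommand{\struct}{\mathcal{O}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mfM}{\mathfrak{M}}
\newcommand{\mfB}{\mathfrak{B}}
\newcommand{\mfP}{\mathfrak{P}}
\newcommand{\mfJ}{\mathfrak{J}}
\newcommand{\Mbar}{\overline{M}}
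\newcommand{\Nq}{\widetilde{N}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\RG}{R\Gamma}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Ob}{\operatorname{Ob}}
\newcommand{\rightiso}{\xrightarrow{\simeq}}

\begin{document}

\title{Quadratic Gromov--Witten invariants in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14N35; Secondary 14F42, 19G38}


\begin{abstract}
	We construct Gromov--Witten invariants of all genera with values in the Grothendieck--Witt ring of a field of characteristic zero, with no integer inverted, for odd-dimensional smooth projective varieties carrying an algebraic spin structure. For Calabi--Yau threefolds we show that the ranks of these invariants determine the classical Gromov--Witten invariants, and that in genus zero the rank is exactly the Gopakumar--Vafa invariant.
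\end{abstract}

\maketitle

\section{Introduction}

Chow--Witt groups and hermitian $\mathrm{K}$-theory have Thom classes for vector bundles with a chosen square root of the determinant, that is, they are $\SLc$-oriented \cite{An20}. An enumerative problem with such an orientation therefore has an answer in the Grothendieck--Witt ring $\GW(k)$ of the base field \cite{Lev20,BW23}. In this way one counts rational curves on del Pezzo surfaces \cite{KLSW23} and twisted cubics on complete intersections \cite{LP22}, and the virtual classes of \cite{Lev21} give quadratic Donaldson--Thomas invariants \cite{LV25}. Over the real numbers there is a signed Gromov--Witten theory in all genera \cite{GZ18}, and one would like to have a quadratic one over an arbitrary field.

There are two difficulties. First, the stack of stable maps has to be oriented. Second, stable maps have automorphisms, so the degree of a Chow--Witt zero-cycle on this stack has denominators, among them powers of $2$. But an element of $\GW(k)[\tfrac12]$ is determined by its rank and signatures, hence all the information beyond the complex and real counts is lost. We deal with the first difficulty by means of \'etale spin structures (Definition~\ref{def:spin}) and with the second by taking the degree in hermitian $\mathrm{K}$-theory.

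\begin{theorem}[Theorem~\ref{thm:orientation} and Corollary~\ref{cor:invariants}]
	Let $X$ be a smooth projective spin variety of odd dimension over a field $k$ of characteristic zero. For every genus $g$ and curve class $\beta$ the virtual canonical bundle of the derived stack of stable maps $\mcM_g(X,\beta)$ has a canonical square root. It gives rise to a degree homomorphism
	\[
	\GW^{[v]}(\mcM_g(X,\beta))\to \GW(k),
	\]
	where $v$ is the virtual dimension. In particular, a spin Calabi--Yau threefold has invariants $\Nq_{g,\beta}(X)\in\GW(k)$ for all $g$ and $\beta$. In a spin family over a smooth base $S$ they are the values of a single element of $\GW(S)$.
\end{theorem}
\noindent Every smooth quintic threefold admits a spin structure, and every Calabi--Yau threefold admits one over a finite extension of $k$. The invariants are not determined by rank and signatures (Remark~\ref{rem:K3}).

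The rank of $\Nq_{g,\beta}(X)$ is an integer, so it cannot be the classical invariant $N_{g,\beta}(X)\in\Q$. Nevertheless the two collections of numbers determine each other.

\begin{theorem}[Theorem~\ref{thm:rank}]
	There are rational numbers $c(g,h,m)$ with $c(g,g,1)=1$ such that for every spin Calabi--Yau threefold $X$ one has
	\[
	\rank \Nq_{g,\beta}(X)=\sum_{m\mid\beta}\ \sum_{h=0}^g c(g,h,m)\,N_{h,\beta/m}(X).
	\]
\end{theorem}
\noindent The proof starts from the virtual Kawasaki formula. Dividing a stable map by an automorphism, we present the inertia stack of $\mcM_g(X,\beta)$ as a pullback of a proper morphism that does not involve $X$. All the contributions can then be evaluated over a smooth curve.

In low genus we find the coefficients explicitly. The answer is simplest in terms of the Gopakumar--Vafa invariants $n_{g,\beta}(X)$.

\begin{theorem}[Theorem~\ref{thm:GV}]
	For a spin Calabi--Yau threefold $X$ one has
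	\begin{align*}
	\rank \Nq_{0,\beta}(X)&=n_{0,\beta}(X),\\
	\rank \Nq_{1,\beta}(X)&=\sum_{m\mid\beta}\big(m\cdot n_{1,\beta/m}(X)+2\dim \mathrm{M}_{m-5}\cdot n_{0,\beta/m}(X)\big),
	\end{align*}
	where $\mathrm{M}_j$ is the space of modular forms of weight $j$ for $\SL_2(\Z)$.
\end{theorem}
\noindent This appears to be new already over $\CC$: the genus zero Gopakumar--Vafa invariant of any projective Calabi--Yau threefold is the Euler characteristic of a square root of the virtual canonical bundle on the stack of stable maps. Behind it is the following vanishing theorem, which takes the place of the Aspinwall--Morrison formula.

\begin{theorem}[Theorem~\ref{thm:acyclic}]
	Let $C\subset X$ be a smooth rational curve with normal bundle $\struct(-1)^{\oplus 2}$. On the component of genus zero covers of $C$ of degree $d\ge 2$ every square root of the virtual canonical bundle is acyclic. Hence these covers contribute zero to $\Nq_{0,\beta}(X)$.
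\end{theorem}

The use of Serre duality to define quadratic degrees of schemes is due to Levine--Raksit \cite{LR20} and Bachmann--Wickelgren \cite{BW23}. Our spin structures are modelled on the real orientations of Georgieva--Zinger \cite{GZ18}. The twist by a square root of the virtual canonical bundle, together with the rigidity argument it allows, was introduced into Donaldson--Thomas theory by Nekrasov--Okounkov \cite{NO16}. Kawasaki's formula was applied to stable maps by Givental--Tonita \cite{GT14}. Jockers--Mayr \cite{JM19} conjectured, and Chou--Lee \cite{CL22,CL23} proved, that the untwisted genus zero quantum $\mathrm{K}$-invariants of a Calabi--Yau threefold are linear combinations of the $n_{0,\beta}$; there the multiple covers do contribute. We do not compare the signatures of our invariants with the invariants of \cite{GZ18}, see Remark~\ref{rem:open}.

Here is the plan of the paper. Section~\ref{section:degree} defines the quadratic degree of an oriented derived stack, and Section~\ref{section:spin} orients the stacks of stable maps. In Section~\ref{section:covers} we study covers of a rigid rational curve. Section~\ref{section:rank} contains the formula for the ranks in all genera, and the last section makes it explicit in genus zero and one.

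The following conventions are in force throughout.

\begin{tabular}{l|l}
	$k$ & a field of characteristic zero\\
	$\langle a\rangle$, $\mathbf{h}$ & the form $ax^2$ and the form $\langle 1\rangle+\langle -1\rangle$ in $\GW(k)$\\
	$\Lambda$ & the \'etale sheaf $\Z/2=\mu_2$\\
	$\mfM_g$, $\delta$ & the stack of prestable curves of genus $g$ and its boundary divisor\\
	$\beta$ & a nonzero Galois invariant numerical class of curves on $X_{\bar k}$\\
	$\mcM_g(X,\beta)$ & the derived stack of stable maps without marked points \cite{STV15}\\
	Calabi--Yau & smooth projective with trivialized canonical bundle
\end{tabular}

\section{Degrees of oriented stacks} \label{section:degree}

In this section $S$ is a smooth $k$-scheme and $p\colon\mcM\to S$ is a proper quasi-smooth derived Deligne--Mumford stack of relative virtual dimension $v$. The determinant $K$ of its relative cotangent complex is the \textit{virtual canonical bundle}.

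\begin{definition}[{cf. \cite[Definition~2.3]{An20}}]
	An \textit{orientation} of $\mcM$ is a line bundle $\mcL$ with an isomorphism $\mcL^{\otimes 2}\rightiso K$.
\end{definition}

Square roots of a line bundle form a $\mu_2$-gerbe on the \'etale site. Thus it is enough to give $\mcL$ on the classical truncation of $\mcM$.

We use Grothendieck--Serre duality in the following form; see \cite{Nir08} and \cite[Section~3]{HP24} for tame stacks, and \cite[Section~3.1]{HL15} and \cite[Chapter~9, Section~7]{GR17} for the dualizing complex in the quasi-smooth case.

\begin{theorem} \label{thm:duality}
	The functor $Rp_*$ preserves perfect complexes and commutes with base change. There is a trace $Rp_*K[v]\to\struct_S$, compatible with base change, such that for every perfect complex $F$ the pairing
	\[
	Rp_*F\otimes Rp_*(F^\vee\otimes K[v])\to\struct_S
	\]
	is perfect.
\end{theorem}

\begin{remark}
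	The trace is normalized as follows. Let $p^\times$ be the right adjoint of $Rp_*$ and let $\Delta$ be the diagonal of $p$, which is finite. Base change gives $p^\times\struct\otimes\Delta^\times\struct\cong\struct$. The complex $\Delta^\times\struct$ is of \'etale local nature, and the fundamental local isomorphism identifies it with $K^\vee[-v]$. The trace is the counit of the adjunction. For $\mcM=[U/G]$ with $U$ finite \'etale over $S$ it equals $|G|^{-1}\Tr_{U/S}$.
\end{remark}

\begin{definition} \label{def:degree}
	Let $\GW^{[v]}(\mcM)$ be the Grothendieck--Witt group of perfect complexes $F$ with a nondegenerate symmetric form $F\otimes F\to\struct[v]$. Given an orientation $\mcL$, Theorem~\ref{thm:duality} endows $Rp_*(F\otimes\mcL)$ with a nondegenerate symmetric form. This defines the \textit{degree homomorphism}
	\[
	\deg_\mcL\colon \GW^{[v]}(\mcM)\to\GW^{[0]}(S)=\GW(S).
	\]
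	If $v$ is divisible by $4$ we put $\deg(\mcM,\mcL)=\deg_\mcL(\struct[v/2])$. For $S=\Spec k$ and $v=0$ this reads
	\[
	\deg(\mcM,\mcL)=[H^0(\mcM,\mcL)]+\sum_{i>0}(-1)^i\dim H^i(\mcM,\mcL)\cdot\mathbf{h}.
	\]
\end{definition}

\begin{lemma} \label{lem:degree}
	Let $\mcL$ be an orientation of $\mcM$ and suppose that $v$ is divisible by $4$.
	\begin{enumerate}
		\item The element $\deg(\mcM,\mcL)$ is additive for disjoint unions and commutes with base change. In particular, its value at a point of $S$ is the degree of the fiber.
		\item For $S=\Spec k$ its rank is $\chi(\mcM,\mcL)$, and it is zero if $\RG(\mcM,\mcL)=0$.
		\item Let $S=\Spec k$ and $v=0$. An isolated reduced point $x$ of the truncation with trivial automorphism group contributes $\Tr_{k(x)/k}\langle a_x\rangle$, where $a_x\in K_x=k(x)$ is the square of a generator of $\mcL_x$.
	\end{enumerate}
\end{lemma}
\begin{proof}
	The first two claims follow from Theorem~\ref{thm:duality}. In the third case the tangent space at $x$ is zero, hence so is the obstruction space, since $v=0$. Thus the component of $\mcM$ at $x$ is the \'etale scheme $\Spec k(x)$.
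\end{proof}

\begin{remark} \label{rem:Euler}
	Let $\mcM$ be the derived zero locus of a section of a relatively oriented rank $n$ vector bundle on a smooth proper $n$-fold. Then $\RG(\mcM,\mcL)$ is the cohomology of a twisted Koszul complex, and $\deg(\mcM,\mcL)$ is the Euler number of \cite{BW23}, up to sign conventions for determinants.
\end{remark}

\section{Spin structures and orientations of stable maps} \label{section:spin}

By a \textit{cocycle} of degree $i$ on a stack we mean a morphism $\Lambda\to\Lambda[i]$ in the derived $\infty$-category of \'etale sheaves, and by its \textit{trivialization} a homotopy class of null-homotopies. A line bundle $I$ has a Kummer cocycle $\kappa(I)$ of degree $2$, whose trivializations are the isomorphism classes of square roots of $I$. The reduced cohomology of $B\SL_r$ vanishes in degrees less than $4$. Hence a vector $\SL$-bundle $V$ has a canonical Chern cocycle $c_2(V)$ of degree $4$, which is trivialized if $V$ is trivialized.

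\begin{definition} \label{def:spin}
	Let $\mathcal{E}=(E,L,\det E\rightiso L^{\otimes 2})$ be a vector $\SLc$-bundle. As in the proof of \cite[Theorem~4.3]{An20}, consider the associated vector $\SL$-bundle $E\oplus L^\vee\oplus L^\vee$. A \textit{spin structure} on $\mathcal{E}$ is a trivialization of the cocycle $c_2(E\oplus L^\vee\oplus L^\vee)$. A \textit{spin variety} is a smooth variety with an $\SLc$-structure and a spin structure on its tangent bundle. For a \textit{spin family} we use the relative tangent bundle. For a Calabi--Yau variety we always take $L=\struct$.
\end{definition}

This is an \'etale mod $2$ variant of the suggestion made in \cite[Remark~2.9]{An20}. A spin structure exists if and only if $c_2(E)+c_1(L)^2=0$ in $H^4(X,\Lambda)$, and then the spin structures form a torsor under $H^3(X,\Lambda)$.

\begin{lemma} \label{lem:examples}
	\begin{enumerate}
		\item A smooth complete intersection in $\PP^N$ of multidegree $(d_i)$ admits the structure of a spin variety if $N+1-\sum d_i$ and $\sum\binom{d_i}{2}$ are even.
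		\item A Calabi--Yau threefold admits a spin structure over a finite extension of $k$.
	\end{enumerate}
\end{lemma}
\begin{proof}
	(1) Put $2l=N+1-\sum d_i$ and $L=\struct(l)$. Then
	\[
	c_2(T_X\oplus L^\vee\oplus L^\vee)=\Big(\sum\tbinom{d_i}{2}-l-l^2\Big)c_1(\struct(1))^2.
	\]

	(2) For a complex Calabi--Yau threefold $w_1=w_2=0$, so all the Wu classes of positive degree vanish, and $c_2\equiv w_4=0$. Thus $c_2$ vanishes over $\bar k$, whence over a finite extension.
\end{proof}

\begin{definition}
	Let $\pi\colon C\to Y$ be a family of prestable curves. For a vector bundle $V$ on $C$ put $\lambda(V)=\det R\pi_*V$, and let $\lambda=\lambda(\struct)$ be the Hodge line bundle. For a rank $r$ vector $\SL$-bundle $V$ put
	\[
	I(V)=\lambda^{r}\otimes\lambda(V)^{-1}.
	\]
	The trace $R\pi_*\Lambda\to\Lambda[-2]$ commutes with base change and takes $c_2(V)$ to a cocycle $\pi_*c_2(V)$ of degree $2$ on $Y$.
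\end{definition}

\begin{lemma} \label{lem:fiber}
	Let $C$ be a prestable curve over an algebraically closed field of characteristic zero, let $r\ge2$, and let $V$ be the universal bundle over $\Bun_{\SL_r}(C)$. This stack is smooth and connected, its first cohomology with coefficients in $\Lambda$ vanishes, and the cohomology classes of $\kappa(I(V))$ and $\pi_*c_2(V)$ coincide.
\end{lemma}
\begin{proof}
	Smoothness holds because $C$ is a curve. For the rest we may work over $\CC$. If $C$ is smooth then $\Bun_{\SL_r}(C)$ has the homotopy type of the space of maps from $C$ to $B\mathrm{SU}(r)$ \cite{AB83}. This space is simply connected since $B\mathrm{SU}(r)$ is $3$-connected, so its second integral cohomology is torsion free. Thus the Riemann--Roch equality $c_1(I(V))=\pi_*c_2(V)$ holds integrally.

	In general let $C_i$ be the components of the normalization. The morphism $\Bun_{\SL_r}(C)\to\prod\Bun_{\SL_r}(C_i)$ is a fiber bundle whose fiber is a product of copies of the simply connected group $\SL_r$, one for each node. Both classes are pulled back along this morphism; for $I(V)$ this is because $\det V$ is trivialized at the nodes.
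\end{proof}

\begin{lemma} \label{lem:universal}
	Let $\mfB$ be the stack of prestable curves of genus $g$ with a vector $\SL$-bundle $V$ of rank $r\ge 2$. The cocycle $\kappa(I(V))-\pi_*c_2(V)$ on $\mfB$ has a unique trivialization that restricts to the tautological one on trivialized bundles.
\end{lemma}
\begin{proof}
	The projection $b\colon\mfB\to\mfM_g$ is smooth, so $b^*$ has a left adjoint $b_\sharp$ commuting with base change \cite{LZ12}. The section given by the trivialized bundle induces a morphism $\Lambda\to b_\sharp\Lambda$; let $P$ be its cofiber. The cohomology of $\mfB$ relative to this section is $\operatorname{Hom}(P,\Lambda[*])$, and the stalks of $P$ compute the reduced homology of the geometric fibers of $b$. By Lemma~\ref{lem:fiber} the complex $P$ lies in cohomological degrees $\le-2$. Hence
	\[
	\operatorname{Hom}(P,\Lambda[1])=0,\qquad \operatorname{Hom}(P,\Lambda[2])=\operatorname{Hom}(\mathcal{H}^{-2}(P),\Lambda).
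	\]
	Our cocycle defines an element of the second group, which vanishes on all stalks by Lemma~\ref{lem:fiber}. This gives existence, and the vanishing of the first group gives uniqueness.
\end{proof}

Consequently, for any family $\pi\colon C\to Y$ and any vector $\SL$-bundle $V$ on $C$, a trivialization of $c_2(V)$ determines a square root of $I(V)$, compatibly with base change.

\begin{definition} \label{def:J}
	Let $X$ be a spin variety and let $f$ be the universal map over $\mcM_g(X,\beta)$. We denote by $J$ the square root of $I(f^*(T_X\oplus L^\vee\oplus L^\vee))$ determined by the spin structure.
\end{definition}

\begin{lemma} \label{lem:auto}
	The automorphism group of every geometric point of $\mcM_g(X,\beta)$ acts trivially on the fiber of $J$.
\end{lemma}
\begin{proof}
	Let $G$ be the automorphism group of $(C,f)$. The map $f$ factors through the prestable curve $D=C/G$. Since $H^3(D,\Lambda)=H^4(D,\Lambda)=0$, for every vector $\SL$-bundle $W$ on $D$ the cocycle $c_2(W)$ has a unique trivialization. Applying Lemma~\ref{lem:universal} to the family $[C/G]\to BG$ we obtain a character $\chi_W$ of $G$. The action on $J$ is one of these characters.

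	If $B$ is a smooth connected affine curve then $H^4(D\times B,\Lambda)=0$. So for a family of bundles parametrized by $B$ the characters $\chi_W$ are the fibers of a line bundle on $BG\times B$, and they are all equal. The stack $\Bun_{\SL_r}(D)$ is smooth and connected, hence every $W$ is joined to the trivial bundle by a chain of such families. For the trivial bundle $\chi_W=1$ by the normalization in Lemma~\ref{lem:universal}.
\end{proof}

Recall that the canonical bundle of $\mfM_g$ is $\lambda(\omega_\pi^{2})(-\delta)$. The Mumford isomorphism $\lambda(\omega_\pi^2)\cong\lambda^{13}(-\delta)$ (\cite[Theorem~5.10]{Mum77}, and \cite{Sai88} for arbitrary genus and prestable curves) gives
\begin{equation} \label{eq:Mumford}
K_{\mfM_g}\cong\lambda^{13}(-2\delta).
\end{equation}
For every $g$ we fix such an isomorphism over $\Q$, as well as the sign conventions for determinants.

\begin{theorem} \label{thm:orientation}
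	Let $X$ be a spin variety of odd dimension $n$. Then
	\[
	\mcL=\lambda^{(11-n)/2}(-\delta)\otimes\lambda(f^*L^\vee)\otimes J
	\]
	is an orientation of $\mcM_g(X,\beta)$. The same formula orients the relative stack of stable maps of a spin family, compatibly with base change. If $n=3$ and $L=\struct$ then $\mcL=\lambda^5(-\delta)\otimes J$.
\end{theorem}
\begin{proof}
	The tangent complex of $\mcM_g(X,\beta)$ over $\mfM_g$ is $R\pi_*f^*T_X$. Hence \eqref{eq:Mumford} yields $K\cong\lambda^{13}(-2\delta)\otimes\lambda(f^*T_X)^{-1}$. By Definition~\ref{def:J},
	\[
	J^{2}\cong\lambda^{n+2}\otimes\lambda(f^*T_X)^{-1}\otimes\lambda(f^*L^\vee)^{-2}.
	\]
	Thus $K\cong\lambda^{11-n}(-2\delta)\otimes\lambda(f^*L^\vee)^2\otimes J^2=\mcL^2$. All the isomorphisms involved commute with base change.
\end{proof}

\begin{definition}
	Let $X$ be a projective spin variety of odd dimension $n$, and suppose that $v=c_1(T_X)\cdot\beta+(n-3)(1-g)$ is divisible by $4$. The \textit{quadratic Gromov--Witten invariant} is
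	\[
	\Nq_{g,\beta}(X)=\deg(\mcM_g(X,\beta),\mcL)\in\GW(k).
	\]
	For a Calabi--Yau threefold $v=0$, so the invariant is defined for all $g$ and $\beta$.
\end{definition}

\begin{corollary} \label{cor:invariants}
	The invariants $\Nq_{g,\beta}$ commute with extensions of the base field. For a projective spin family over a smooth $k$-scheme $S$ and a locally constant family of classes $\beta$, the invariants of the fibers are the values of one element of $\GW(S)$. In particular, they are constant if $S=\A^N$.
\end{corollary}
\begin{proof}
	Combine Theorem~\ref{thm:orientation} with Lemma~\ref{lem:degree} and the homotopy invariance of Grothendieck--Witt groups of smooth schemes \cite{Sch17}.
\end{proof}

\begin{remark}
	Changing the spin structure by $\gamma\in H^3(X,\Lambda)$ twists $\mcL$ by the $\mu_2$-torsor $\pi_*f^*\gamma$. For instance, for $a\in k^*$ and a line bundle $H$ the class $\gamma=(a)\cup c_1(H)$ multiplies $\Nq_{g,\beta}(X)$ by $\langle a\rangle^{H\cdot\beta}$.
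\end{remark}

\begin{remark} \label{rem:K3}
	Let $Z$ be the quartic surface $\sum_{i=0}^3 a_ix_i^4=0$, let $E$ be an elliptic curve and put $X=Z\times E$. This threefold admits a spin structure since $c_2(T_Z)=6c_1(\struct(1))^2$. The stack $\mcM_1(X,[E])$ is the derived scheme of constant maps $E\to Z$, that is, the derived zero locus of the zero section of $T_Z$. Its orientations differ by constants because $Z_{\bar k}$ is simply connected. By Remark~\ref{rem:Euler} and \cite{LR20}, the invariant is a scalar multiple of the quadratic Euler characteristic of $Z$. The latter is computed in \cite{Lev20}, and for some $a\in k^*$ we get
	\[
	\Nq_{1,[E]}(X)=\langle a\rangle+\langle -a\,a_0a_1a_2a_3\rangle+11\,\mathbf{h}.
	\]
	The discriminant of this form recovers $a_0a_1a_2a_3$ modulo squares, even if $k$ has no orderings.
\end{remark}

\section{Covers of a rigid rational curve} \label{section:covers}

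Let $Y$ be the total space of $\struct(-1)^{\oplus2}$ over $\PP^1_\CC$. Its canonical bundle is trivial, and it has a unique spin structure since $H^3(Y,\Lambda)=H^4(Y,\Lambda)=0$. We allow rational weights for actions of $\Gm$, passing to a finite cover of $\Gm$ when necessary. Let $\Gm$ act on $Y$ with tangent weights $(1,-\frac12,-\frac12)$ at $0\in\PP^1$ and $(-1,\frac12,\frac12)$ at $\infty$, the first entry being the direction of $\PP^1$.

\begin{definition}
	For a virtual representation $W=\sum m_at^a$ of $\Gm$ put $\|W\|=\sum m_a|a|$. We write $W^+$ and $W^-$ for the parts of positive and negative weight.
\end{definition}

\begin{lemma} \label{lem:linearize}
	Every orientation $\mcL$ of $\mcM_g(Y,d)$ has a $\Gm$-equivariant structure compatible with $\mcL^2\cong K$. If $T_x$ is the virtual tangent space at a fixed point $x$, then $\mcL_x\otimes\det T_x^-$ has weight $-\frac12\|T_x\|$.
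\end{lemma}
\begin{proof}
	Let $M$ be a connected component. The two pullbacks of $\mcL$ to $\Gm\times M$ differ by a $\mu_2$-torsor trivialized over $\{1\}\times M$. By the K\"unneth formula this trivialization extends after a double cover of $\Gm$, and the cocycle condition holds by connectedness. The weight of $\mcL_x$ is $-\frac12$ times the weight of $\det T_x$, which gives the second claim.
\end{proof}

Let $x=(C,f)$ be a fixed point of $\mcM_g(Y,d)$, $d\ge1$. Recall \cite{GP99} that every component $C_e$ of $C$ which is not contracted, called an \textit{edge}, is a cover $z\mapsto z^{d_e}$ of $\PP^1$. It can meet the rest of $C$ only at its two \textit{ends}, the points over $0$ and $\infty$. Let $\ell_e\in\{0,1,2\}$ be the number of its ends that are smooth points of $C$.

\begin{lemma} \label{lem:norm}
	One has
	\[
	\|T_x\|=2-2g+\sum_e\Big(a(d_e)+\frac{2-2\ell_e}{d_e}\Big),\qquad a(m)=\sum_{j=1}^{m-1}\Big(1-\Big|\frac{2j}{m}-1\Big|\Big).
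	\]
	In particular, $\|T_x\|>0$ if $g=0$ and $d\ge2$. If $g=1$ then $\|T_x\|\ge0$, with equality exactly when $d_e=\ell_e=1$ for all $e$.
\end{lemma}
\begin{proof}
	Let $C_w$ be the connected components of the reduced preimage of $\{0,\infty\}$, and let $n_w$ be the number of ends on $C_w$. The normalization sequence gives
	\[
	T_x=T_C\mfM_g+\sum_e\RG(C_e,f^*T_Y)+\sum_w\big(\chi(\struct_{C_w})-n_w\big)T_{Y,f(C_w)}.
	\]
	In the first term an end of $e$ lying at a node contributes $1/d_e$ to $\|\cdot\|$ through the smoothing of the node. An end lying at a smooth point contributes $-1/d_e$ through the automorphism that moves it. All the other weights are zero, so this term gives $\sum_e(2-2\ell_e)/d_e$.

	The weights of $H^0(C_e,f^*T_{\PP^1})$ are $j/d_e$ for $|j|\le d_e$, and those of $H^1(C_e,f^*\struct(-1))$ are $j/d_e-\frac12$ for $0<j<d_e$. Hence $\|\RG(C_e,f^*T_Y)\|=2+a(d_e)$. Finally, $\|T_{Y,0}\|=\|T_{Y,\infty}\|=2$, and $\sum_w(\chi(\struct_{C_w})-n_w)$ equals $1-g$ minus the number of edges. This proves the formula.

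	For the remaining claims note that $a(1)=0$, that $a(m)>0$ for $m\ge2$, and that $\ell_e=2$ only if $C=C_e$.
\end{proof}

\begin{theorem} \label{thm:acyclic}
	Let $X$ be a smooth threefold with trivial canonical bundle over an algebraically closed field of characteristic zero, and let $C\subset X$ be a smooth projective curve of genus $h$ with normal bundle $N$. Consider one of the following families of stable maps.
	\begin{enumerate}
		\item $h=0$, $N\cong\struct(-1)^{\oplus 2}$, and the maps of genus $0$ and degree $d\ge2$ onto $C$.
		\item $H^0(C,N)=0$, and the maps of genus $h+1$ and degree $1$ onto $C$.
	\end{enumerate}
	This family is an open and closed substack $\mcM$ of the derived stack of stable maps to $X$, and $\RG(\mcM,\mcL)=0$ for every orientation $\mcL$ of $\mcM$.
\end{theorem}
\begin{proof}
	We may work over $\CC$. The maps to $C$ form a smooth proper stack $M$, namely $\Mbar_{0,0}(\PP^1,d)$ in the first case and $C\times\Mbar_{1,1}$ in the second one \cite{Pan99}. Since $H^0(f^*N)=0$, the tangent spaces of $M$ are those of the stack of maps to $X$. Thus $M$ is open and closed in its truncation. The obstruction bundle is $\Ob=R^1\pi_*f^*N$, the homotopy sheaves of $\struct_\mcM$ are $\bigwedge^j\Ob^\vee$, and $K|_M=K_M\otimes\det\Ob$. It suffices to show that every bundle
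	\[
	F=\mcL|_M\otimes\textstyle\bigwedge^j\Ob^\vee
	\]
	is acyclic.

	(1) The data $M$, $\Ob$ and $K|_M$ are the same as for $Y$, so $F$ is equivariant by Lemma~\ref{lem:linearize}. We estimate the weights as in \cite{Tel00}. The stack $M$ has a filtration by closed substacks whose strata are the Bia{\l}ynicki-Birula cells \cite{Opr06}. Each cell $U$ is an affine fibration over a component $Z$ of the fixed locus. Along $Z$ its relative tangent bundle is $T_M^+$ and its normal bundle $N_U$ is $T_M^-$. The local cohomology of $F$ along $U$ has an exhaustive filtration whose graded pieces are shifts of
	\[
	\RG(U,F\otimes\det N_U\otimes\operatorname{Sym}^iN_U).
	\]
	Functions on the fibers of $U\to Z$ have nonpositive weights. So every weight occurring here is at most the largest weight of $F_x\otimes\det T_{M,x}^-$, $x\in Z$. This in turn is at most the weight of
	\[
	\mcL_x\otimes\det(\Ob_x^-)^\vee\otimes\det T_{M,x}^-=\mcL_x\otimes\det T_x^-,
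	\]
	which is negative by Lemmas~\ref{lem:linearize} and~\ref{lem:norm}. Hence all the weights of $H^*(M,F)$ are negative. Inverting the action does not change $\|T_x\|$, so they are also all positive, and $H^*(M,F)=0$.

	(2) The stack $\Mbar_{1,1}=\PP(4,6)$ has Picard group $\Z\lambda$ and canonical bundle $\lambda^{-10}$. On a fiber of $M\to C$ we have $\Ob\cong(\lambda^{-1})^{\oplus 2}$, whence $\mcL\cong\lambda^{-6}$. So $F$ restricts to a sum of copies of $\lambda^{j-6}$ with $0\le j\le2$, and these line bundles are acyclic.
\end{proof}

\begin{corollary} \label{cor:enumerative}
	Let $X$ be a spin Calabi--Yau threefold over $k$. Suppose that every stable map of genus $g$ and class $\beta$ to $X_{\bar k}$ either is an embedding of a smooth curve with $H^0(N)=0$, or belongs to one of the families of Theorem~\ref{thm:acyclic}. Then
	\[
	\Nq_{g,\beta}(X)=\sum_x\Tr_{k(x)/k}\langle a_x\rangle,
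	\]
	where $x$ runs over the closed points of $\mcM_g(X,\beta)$ corresponding to embeddings.
\end{corollary}
\begin{proof}
	The union of the families of Theorem~\ref{thm:acyclic} is defined over $k$, and $\mcL$ is acyclic on it. Apply Lemma~\ref{lem:degree}.
\end{proof}

In genus one the multiple covers are not always acyclic. We compute their Euler characteristic.

\begin{lemma} \label{lem:sign}
	Let $\delta_{\mathrm{sep}}\subset\Mbar_{1,d}$ be the divisor of curves with a separating node. The multiplicity of the sign representation of $S_d$ in $\chi(\Mbar_{1,d},\lambda^{-6}(-\delta_{\mathrm{sep}}))$ is $(-1)^d\dim\mathrm{M}_{d-5}$.
\end{lemma}
\begin{proof}
	The divisor $\delta_{\mathrm{sep}}$ has simple normal crossings, and its components are indexed by the subsets $A\subseteq\{1,\dots,d\}$ with $|A|\ge2$. Resolve its structure sheaf by those of the intersections of components. A nonempty intersection corresponds to a family of subsets that are pairwise nested or disjoint, and it is a product of one $\Mbar_{1,m}$ and several $\Mbar_{0,m'}$. A transposition inside a minimal member of the family preserves every member. It acts trivially on the cohomology of $\lambda^{-6}$ on the intersection because $\RG(\Mbar_{0,m'},\struct)=\CC$. Hence these terms do not contain the sign representation, and we may omit $\delta_{\mathrm{sep}}$.

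	The line bundle $\lambda$ and the modular forms of weights $4$ and $6$ define an $S_d$-invariant morphism $q\colon\Mbar_{1,d}\to\PP(4,6)$. It is isomorphic to a composition of $d-1$ universal curves, each having a section and $R^1\pi_*\struct=\lambda^{-1}$. Thus $R^iq_*\struct=\lambda^{-i}\otimes W_i$ for some representations $W_i$ of $S_d$. The fiber of $q$ over a smooth curve $E$ is equivariantly birational to $E^d/E$, so $W_i$ is the $i$-th exterior power of the standard $(d-1)$-dimensional representation. It contains the sign representation only for $i=d-1$, and then once. The multiplicity in question is therefore
	\[
	(-1)^{d-1}\chi(\PP(4,6),\lambda^{-5-d})=(-1)^d\dim H^0(\PP(4,6),\lambda^{d-5}).\qedhere
	\]
\end{proof}

\begin{lemma} \label{lem:genusone}
	For the orientation of Theorem~\ref{thm:orientation} one has
	\[
	\chi(\mcM_1(Y,d),\mcL)=2\dim\mathrm{M}_{d-5}.
	\]
\end{lemma}
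\begin{proof}
	By the virtual localization formula in $\mathrm{K}$-theory \cite{Qu18}, the character of $\RG(\mcL)$ is the sum over the fixed components $Z$, with virtual normal bundles $N$, of the series
	\[
	(-1)^{\rank N^-}\chi\big(Z,\struct_Z^\vir\otimes\mcL\otimes\det N^-\otimes\operatorname{Sym}(N^-)\otimes\operatorname{Sym}(N^+)^\vee\big).
	\]
	By Lemmas~\ref{lem:linearize} and~\ref{lem:norm} only nonpositive weights occur. Inverting the action we see that the character is a constant. Only the components with $\|T_x\|=0$ contribute to this constant. There are two of them, $Z_0$ and $Z_\infty$. They parametrize a genus one curve contracted to $0$ or to $\infty$ with $d$ edges of degree one attached. Both are isomorphic to $[\Mbar_{1,d}/S_d]$ and have no obstructions of weight zero.

	Let $\psi_i$ be the cotangent lines at the marked points. On $Z_\infty$ the decomposition from the proof of Lemma~\ref{lem:norm} gives, up to a character of $\Gm$,
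	\[
	N^-=\struct-\lambda^{-1}+\bigoplus\psi_i^{-1},\qquad \det N^-=\lambda\otimes\sgn\otimes\bigotimes\psi_i^{-1}.
	\]
	The divisor of curves with a nonseparating node is cut out by the discriminant, an invariant section of $\lambda^{12}$. Hence
	\[
	\struct(-\delta)|_{Z_\infty}=\lambda^{-12}(-\delta_{\mathrm{sep}})\otimes\bigotimes\psi_i.
	\]
	No sign character appears here, since a local equation of $\delta$ is the product of the smoothing parameters of the nodes. The contracted curve does not contribute to $I(f^*T_Y)$, so $J|_{Z_\infty}$ is a torsion line bundle. By Lemma~\ref{lem:auto} and Kawasaki's Riemann--Roch formula it does not affect Euler characteristics. Thus $Z_\infty$ contributes
	\[
	(-1)^d\chi\big(Z_\infty,\lambda^{-6}(-\delta_{\mathrm{sep}})\otimes\sgn\big)=\dim\mathrm{M}_{d-5}
	\]
	by Lemma~\ref{lem:sign}.

	The contribution of $Z_0$ is obtained by exchanging $N^+$ and $N^-$. It is the same by Serre duality on $Z_\infty$, because $K_{Z_\infty}=\mcL^2\otimes\det N$ and $\rank N=-\dim Z_\infty$.
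\end{proof}

\section{Ranks and classical Gromov--Witten invariants} \label{section:rank}

Ranks and classical invariants do not change under field extensions, so from now on we work over $\CC$. Besides Calabi--Yau threefolds we allow $X$ to be a \textit{local curve}. By this we mean the total space of a rank $2$ bundle $N$ on a smooth projective curve $C$ with $\det N\cong\omega_C$, considered in a degree $d$ such that $H^0(f^*N)=0$ for all nonconstant stable maps $f$ to $C$ of degree at most $d$. In these degrees the stacks of stable maps are proper. A local curve has a unique spin structure.

We recall the virtual Kawasaki formula \cite{Ton14,RS21} for $\mcM=\mcM_g(X,\beta)$. On the inertia stack $\mathcal{IM}$ the tautological automorphism splits the pullback of a perfect complex $F$ into eigencomplexes $F_\zeta$. For the tangent complex $T$ the summand $T_1$ defines a virtual class on $\mathcal{IM}$, and
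\begin{equation} \label{eq:Kawasaki}
\chi(\mcM,F)=\int_{[\mathcal{IM}]^\vir}\tau(F,T),\qquad
\tau(F,T)=\frac{\operatorname{td}(T_1)\sum_\zeta\zeta\operatorname{ch}(F_\zeta)}{\prod_{\zeta\ne1}\prod_y(1-\zeta^{-1}e^{-y})}.
\end{equation}
Here $y$ runs over the Chern roots of $T_\zeta$, and the product is extended multiplicatively to complexes.

Fix an integer $s\ge 1$. Let $\mfJ$ be the stack of prestable curves $C$ of genus $g$ with an automorphism $\sigma$ such that $\sigma^s=1$. It is smooth, and its tangent complex is the invariant part of that of $\mfM_g$. The quotients $C/\sigma$ form a family of prestable curves of genus at most $g$ over $\mfJ$.

\begin{definition}[{cf. \cite{Cos06}}]
	A morphism $\rho\colon D'\to D$ of prestable curves is a \textit{contraction} if its stabilization as a map to $D$ is an isomorphism. In this case $R\rho_*\struct=\struct$. Let $\mfP_h$ be the stack of triples $(C,\sigma,u\colon C\to D)$ where $(C,\sigma)$ belongs to $\mfJ$, the curve $D$ is prestable of genus $h$, and $u$ is a $\sigma$-invariant stable map inducing a contraction $C/\sigma\to D$. We denote by $p\colon\mfP_h\to\mfM_h$ the morphism that remembers $D$, and by $P(D)$ its fiber.
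\end{definition}

\begin{lemma} \label{lem:P}
	The stack $\mfP_h$ is \'etale over $\mfJ$, hence smooth. The morphism $p$ is proper and of Deligne--Mumford type.
\end{lemma}
\begin{proof}
	Since $R\rho_*\struct=\struct$, a contraction extends uniquely to every infinitesimal deformation of its source, by taking the direct image of the structure sheaf. Stability of $u$ is an open condition. This proves the first claim.

	For a family $D\to B$ consider the stable maps of genus $g$ to its fibers having degree at most $s$ over every component. They are bounded, so the stack of relative stable maps of the corresponding total degrees is proper over $B$, and so is its inertia stack. On the inertia stack the condition $\sigma^s=1$ is open and closed. The condition that $C/\sigma\to D$ be a contraction says that its stabilization is the identity map of $D$. This is open, and it is closed because the stack of stable maps is separated. Thus $\mfP_h\times_{\mfM_h}B$ is open and closed in a proper Deligne--Mumford stack over $B$.
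\end{proof}

As a morphism of Deligne--Mumford type between smooth stacks, $p$ has a refined pullback $p^!$ \cite{Man12}. In particular, every fiber $P(D)$ carries a virtual class.

\begin{lemma} \label{lem:inertia}
	Suppose that $s$ is divisible by the orders of all automorphisms of points of $\mcM=\mcM_g(X,\beta)$. The composition $(u,\varphi)\mapsto\varphi\circ u$ identifies $\mathcal{IM}$ with the open and closed part of
	\[
	\coprod_{h\le g}\ \coprod_{\beta'\neq0}\ \mfP_h\times_{\mfM_h}\mcM_h(X,\beta')
	\]
	where $\varphi_*u_*[C]=\beta$. Under this identification $[\mathcal{IM}]^\vir$ is the corresponding part of $\sum p^![\mcM_h(X,\beta')]^\vir$.
\end{lemma}
\begin{proof}
	Let $\varphi\colon D\to X$ be stable. We first check that $\varphi u$ is stable if and only if $u$ is. One implication is obvious. For the other one consider a component $C_1$ of $C$ contracted by $\varphi u$ but not by $u$. It is finite over a component $D_1$ contracted by $\varphi$. A node of $D$ on $D_1$ comes from a node of $C/\sigma$, and every point of $C$ above a node of $C/\sigma$ is a node. Hence on the normalizations the preimage of a special point is special, and $C_1$ is stable because $D_1$ is.

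	So the composition is well defined. Its inverse takes $(C,f,\sigma)$ to the stabilization $\varphi\colon D\to X$ of $C/\sigma\to X$ together with the induced map $u\colon C\to D$.

	The virtual class of $\mathcal{IM}$ is defined by the relative obstruction theory $\RG(C,f^*T_X)^\sigma$ over $\mfJ$. Since $(Ru_*\struct_C)^\sigma=\struct_D$, pullback along $u$ identifies it with the obstruction theory $\RG(D,\varphi^*T_X)$ of $\mcM_h(X,\beta')$ over $\mfM_h$. The claim follows from Lemma~\ref{lem:P} and the compatibility of virtual classes with base change \cite[Proposition~7.2]{BF97}, \cite[Section~4]{Man12}.
\end{proof}

\begin{definition} \label{def:c}
	On $\mfP_h$ consider the class
	\[
	\tau_0=\tau\big(\lambda^5(-\delta),\ T\mfM_g\oplus R\pi_*\struct_C^{\oplus3}\big).
	\]
	For a smooth curve $D$ of genus $h$ let $P_m(D)\subseteq P(D)$ be the part where $u$ has degree $m$, and put
	\[
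	c(g,h,m)=\int_{[P_m(D)]^\vir}\tau_0.
	\]
	Here $s$ is taken to be divisible by the orders of all automorphisms of stable maps of genus $g$ and degree $m$ to smooth curves of genus $h$. The number does not depend on $D$, since $p$ is proper and the stack of smooth curves is connected. It is rational, since Galois conjugation of the roots of unity in $\tau_0$ amounts to replacing $\sigma$ by a power.
\end{definition}

\begin{theorem} \label{thm:rank}
	Let $X$ be a spin Calabi--Yau threefold or a local curve. Then
	\[
	\chi(\mcM_g(X,\beta),\mcL)=\sum_{m\mid\beta}\ \sum_{h=0}^gc(g,h,m)\,N_{h,\beta/m}(X),
	\]
	and $c(g,g,1)=1$. In particular, the ranks of the invariants $\Nq_{g,\beta}(X)$ do not depend on the spin structure, and they determine all the $N_{g,\beta}(X)$.
\end{theorem}
\begin{proof}
	Take $s$ sufficiently divisible. The virtual dimension of $\mcM_h(X,\beta')$ is zero, so we may write
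	\[
	[\mcM_h(X,\beta')]^\vir=\sum_i r_i\,(x_i)_*[\Spec\CC],\qquad \sum_i r_i=N_{h,\beta'}(X),
	\]
	for some $r_i\in\Q$ and some $\CC$-points $x_i$. By \eqref{eq:Kawasaki} and Lemma~\ref{lem:inertia}, the Euler characteristic is the sum, over all $h$, $\beta'$ and $i$, of $r_i$ times
	\begin{equation} \label{eq:local}
	\int_{[P(D)_\beta]^\vir}\tau(\mcL,T).
	\end{equation}
	Here $x_i=(D,\varphi)$, and $P(D)_\beta$ is the part of $P(D)$ where $\varphi_*u_*[C]=\beta$. We will show that \eqref{eq:local} equals $c(g,h,m)$ if $\beta=m\beta'$, and vanishes if $\beta$ is not an integer multiple of $\beta'$.

	First we remove $X$ from the integrand. On $P(D)$ the class of $T$ is that of $T\mfM_g\oplus R\pi_*u^*\varphi^*T_X$. The bundle $\varphi^*T_X$ has trivial determinant, so by Lemma~\ref{lem:fiber} it can be deformed to $\struct_D^{\oplus3}$. Hence in the rational cohomology of $P(D)$ the eigencomplexes of $R\pi_*u^*\varphi^*T_X$ have the same Chern characters as those of $R\pi_*\struct_C^{\oplus3}$. In particular $c_1(J)=\frac12c_1(I(u^*\varphi^*T_X))=0$. Moreover, $\sigma$ acts trivially on $J$ by Lemma~\ref{lem:auto}. Thus $\tau(\mcL,T)=\tau_0$ on $P(D)$.

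	Now choose a smoothing $\mathcal{D}$ of $D$ over $B=\Spec\CC[[t]]$. The map $\varphi$ need not extend to $\mathcal{D}$, but it is no longer needed. The stack $P(D)$ is a disjoint union of parts indexed by the vectors $(m_j)$ of degrees of $u$ over the components $D_j$ of $D$, and $P(D)_\beta$ is the union of the parts with $\sum m_j\varphi_*[D_j]=\beta$. Since $\mfP_h\times_{\mfM_h}B$ is proper over a henselian base, this decomposition extends to it. By conservation of number, the integral of $\tau_0$ over the special fiber of each part equals the integral over its generic fiber.

	A map of degree $m$ onto the generic fiber of $\mathcal{D}$ specializes to a map with $u_*[C]=m[D]$. Hence a part with nonconstant $(m_j)$ has empty generic fiber and contributes zero. The part with all $m_j$ equal to $m$ contributes $c(g,h,m)$, and it lies in $P(D)_\beta$ exactly when $m\beta'=\beta$. This proves the formula.

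	A stable map of genus $g$ and degree one onto a smooth curve of genus $g$ is an isomorphism. So for $h=g$ the stack $P_1(D)$ is a reduced point at which $p$ is \'etale and $\sigma=1$, whence $c(g,g,1)=1$. The formula can therefore be inverted by induction on the genus and the degree.
\end{proof}

\begin{remark}
	The proof applies without changes to any perfect complex on $\mfM_g$ in place of $\lambda^5(-\delta)\otimes J$. In particular, the ordinary unpointed quantum $\mathrm{K}$-invariants of a Calabi--Yau threefold are universal linear combinations of its Gromov--Witten invariants in all genera. A relation of this kind was suggested in \cite[Section~4.3]{CL22}.
\end{remark}

\section{Ranks and Gopakumar--Vafa invariants} \label{section:GV}

\begin{definition}
	The \textit{Gopakumar--Vafa invariants} $n_{g,\beta}(X)$ are defined by
	\[
	\sum_{g,\beta}N_{g,\beta}(X)u^{2g-2}Q^\beta=\sum_{g,\beta}n_{g,\beta}(X)\sum_{m\ge1}\frac1m\Big(2\sin\frac{mu}{2}\Big)^{2g-2}Q^{m\beta}.
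	\]
	For Calabi--Yau threefolds they are integers \cite{IP18}, but we will not use this.
\end{definition}

\begin{theorem} \label{thm:GV}
	There are rational numbers $w(g,h,m)$ such that for every spin Calabi--Yau threefold $X$ over a field of characteristic zero
	\[
	\rank\Nq_{g,\beta}(X)=\sum_{m\mid\beta}\ \sum_{h=0}^gw(g,h,m)\,n_{h,\beta/m}(X).
	\]
	They have the following properties.
	\begin{enumerate}
		\item $w(g,g,1)=1$, and $w(g,h,1)$ is an integer for all $h\le g$.
		\item $w(0,0,m)=0$ for $m\ge2$. Thus $\rank\Nq_{0,\beta}(X)=n_{0,\beta}(X)$.
		\item $w(1,0,m)=2\dim\mathrm{M}_{m-5}$ and $w(1,1,m)=m$ for all $m\ge 1$.
	\end{enumerate}
\end{theorem}
\begin{proof}
	Substituting the definition of the $n_{h,\beta}$ into Theorem~\ref{thm:rank} gives the formula, with $w(g,g,1)=1$. It is valid for local curves as well, and we use them to find the coefficients.

	(1) Let $C$ be a curve of genus $h$, let $A$ be a line bundle of degree $h-1$ on $C$ without sections, and consider $N=A\oplus(\omega_C\otimes A^\vee)$ in degree one. By \cite{Pan99} one has
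	\[
	\sum_gN_{g,1}u^{2g-2}=\Big(2\sin\frac u2\Big)^{2h-2}.
	\]
	So $n_{h,1}=1$ and $n_{g,1}=0$ for $g\ne h$. Hence $w(g,h,1)$ is the Euler characteristic of $\mcL$ on the stack of stable maps of genus $g$ and degree one, which is an integer.

	(2) For the local curve $Y$ of Section~\ref{section:covers} one has $N_{0,d}=1/d^3$ \cite{Voi96} and $N_{1,d}=1/(12d)$ \cite{GP99}. So the only nonzero Gopakumar--Vafa invariant of $Y$ in genus at most one is $n_{0,1}=1$, and
	\[
	w(g,0,m)=\chi(\mcM_g(Y,m),\mcL),\qquad g=0,1.
	\]
	For $g=0$ and $m\ge2$ this is zero by Theorem~\ref{thm:acyclic}.

	(3) The first equality follows from the last formula and Lemma~\ref{lem:genusone}. For the second one let $E$ be an elliptic curve and $N=A\oplus A^\vee$, where $A$ is a nontorsion line bundle of degree zero. There are no nonconstant maps of genus zero. The stable maps of genus one and degree $d$ are the connected \'etale covers of $E$, and there are $\sum_{m\mid d}m$ of them. Each is an isolated unobstructed point, and its automorphism group consists of $d$ translations. Hence $N_{1,d}=\sum_{m\mid d}1/m$, that is, $n_{1,d}=1$ for all $d$.

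	Translations act trivially on $\lambda$, and on $J$ by Lemma~\ref{lem:auto}. So every cover contributes $1$ to the Euler characteristic of $\mcL$. Thus $\sum_{m\mid d}w(1,1,m)=\sum_{m\mid d}m$ for all $d$, whence $w(1,1,m)=m$.
\end{proof}

\begin{remark} \label{rem:open}
	Theorem~\ref{thm:GV} shows that in positive genus the rank is in general not the Gopakumar--Vafa invariant itself, and we do not know a closed formula for the $w(g,h,m)$ with $g\ge2$. For $k=\mathbb{R}$ and under the assumptions of Corollary~\ref{cor:enumerative}, the signature of $\Nq_{g,\beta}(X)$ is a signed count of real embedded curves. In general we expect the signatures to be universal combinations of the real Gromov--Witten invariants of \cite{GZ18}. Our method would require a hermitian analogue of \eqref{eq:Kawasaki} for this, and we have not proved it.
\end{remark}

\end{document}
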